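# Singular flows of incompressible fluids with smooth convex constitutive laws

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that interior $C^1$ regularity fails for the Stokes system with shear-dependent viscosity in every dimension $n\ge4$, for a smooth strongly convex law with any prescribed power growth. In dimension three it fails for an isotropic law in which the Frobenius norm of the strain rate is replaced by an arbitrarily close norm. For these laws, Ladyzhenskaya's equations develop singularities in finite time from rest under a smooth force, even when weak solutions are global and unique.

## 1. Introduction

Let $\mathbb S$ be the space of trace-free symmetric $n\times n$ matrices, with Frobenius norm $|A|$, and let $Du$ be the symmetric gradient. We call $W\in C^\infty(\mathbb S)$ a *$p$-potential* if it is even, isotropic (invariant under orthogonal conjugation), and satisfies, for some $\lambda>0$,
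$$\lambda(1+|A|)^{p-2}\,\mathrm{Id}\le\nabla^2W(A)\le\lambda^{-1}(1+|A|)^{p-2}\,\mathrm{Id}.$$
With $S=\nabla W$, consider
$$-\operatorname{div}S(Du)+\nabla\pi=0,\qquad \operatorname{div}u=0,\tag{1.1}$$
and, for $\iota\in\{0,1\}$,
$$\partial_tu+\iota\,u\cdot\nabla u-\operatorname{div}S(Du)+\nabla\pi=F,\qquad\operatorname{div}u=0.\tag{1.2}$$
The fluid is *generalized Newtonian* if $W(A)=\Phi(|A|)$, so that $S(A)=\nu(|A|)A$.

### Known results

Dong and Li [DL] proved spatial $C^{1,\alpha}$ estimates for linear Stokes systems whose coefficients are Hölder continuous in space; see also [CD, DLW]. Non-Newtonian fluids are a principal motivation for this theory. There the coefficients depend on $Du$, so a Schauder bootstrap can start only once $Du$ is known to be continuous. Whether it is continuous is Hilbert's nineteenth problem for viscous fluids.

* For $n=2$, $C^{1,\alpha}$ regularity holds [KMS, DKS].
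* For $n\ge3$, only partial regularity is known for general laws; see [FS] for (1.1) and [Se] for (1.2). Everywhere regularity for symmetric-gradient and Stokes systems is recorded as open in [BD, CGPS].
* For unconstrained functionals depending on $|\nabla u|$, regularity holds in all dimensions by Uhlenbeck's theorem [U].
* Singular minimizers of convex functionals were found by Nečas [N], Šverák and Yan [SY], and Mooney and Savin [MS]. Their integrands are not isotropic functions of $Du$. The divergence-free examples in [HLS] solve linear systems with discontinuous coefficients.
* Blow-up with smooth forcing was recently obtained for the Newtonian equations [O, LR]. It is driven by convection.

### New results

**Theorem 1.** *Let $n\ge3$ and $1<p<\infty$. There are a $p$-potential $W$ and a Lipschitz, one-homogeneous weak solution $U$ of (1.1) on $\mathbb R^n$ such that $|DU|$ is discontinuous at the origin and the pressure is unbounded there. Moreover:*

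*(a) If $n\ge4$, then $W(A)=\Phi(|A|)$ is generalized Newtonian.*

*(b) If $n=3$, then $W(A)=\Phi(\|A\|)$ for $|A|\ge1$, where $\|\cdot\|$ is an isotropic norm. It can be taken arbitrarily close to $|\cdot|$ in $C^2$ of the unit sphere.*

*For $n=3,4$, $U$ is smooth away from the origin.*

By convexity, $U$ is the unique minimizer of $\int_{B_1}W(Du)$ among divergence-free fields with its boundary values. Thus Uhlenbeck's theorem has no general analogue for fluids.

**Theorem 2.** *Let $n\ge3$, $p\ge2$, $\iota\in\{0,1\}$ and $T>0$, and let $W$ be as in Theorem 1. There is $F\in C^\infty(\mathbb T^n\times[0,\infty))$ for which (1.2) with $u(0)=0$ has no smooth solution on $\mathbb T^n\times[0,T]$.*

*If $\iota=0$ or $p\ge(n+2)/2$, the unique weak solution satisfies $u(t)=V$ for all $t\ge T$, where $V$ is Lipschitz but not $C^1$.*

The laws are constructed together with the solutions. We do not settle the case of pure power laws, or of laws depending exactly on $|Du|$ in dimension three. For the latter, our construction is exactly borderline (see Section 3).

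### Method

We perturb a uniaxial extensional flow by an axisymmetric field with a logarithmic pressure. If both the strain and the stress are strictly monotone from one pole to the other, they define a convex law. The linearized inequalities can be solved, but the solution we find is singular at one pole. We remove this singularity by inserting a thin cone of almost inviscid fluid. Fitting an integrand to a homogeneous map is the strategy of [N, SY, MS]; for generalized Newtonian laws only a function of one variable is available.

In Sections 2–5, $n\in\{3,4\}$.

## 2. Axisymmetric one-homogeneous fields

Put
$$r=|x|,\qquad y=x_n/r=\cos\theta,\qquad a=1-y^2,\qquad q=a^{(n-1)/2}.$$
Primes on functions of $y$ denote $d/dy$. To a function $h(y)$ we associate
$$f=\tfrac1n\big((n-1)yh-ah'\big),\qquad \omega=f'-2h,\qquad \beta=(f-yh)',$$
$$\psi=aq(h-yh')=aq(\beta-\omega).$$
A subscript on $h$ is inherited by these quantities. Let $Lf=af''-(n-1)yf'+2nf$. Differentiation gives
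$$(qh)'=-n\frac qaf,\quad (q\omega)'=\frac qaLf,\quad (aqh')'=q\big((n-1)h-nf'\big),\quad \psi'=nyq\omega.\tag{2.1}$$

Define
$$U_h=(f-yh)x+rh\,e_n .$$
If $h\in C^\infty[-1,1]$, this field is smooth away from $0$. In the spherical frame, $D=DU_h$ has entries
$$D_{rr}=f,\qquad D_{r\theta}=-\tfrac12\sqrt a\,f',\qquad D_{\theta\theta}=f-yh+ah',$$
and it acts as $D_\perp=f-yh$ on the remaining $n-2$ directions. Hence $\operatorname{div}U_h=0$. In cylindrical coordinates $(\rho,x_n)$,
$$D_{\rho\rho}=D_\perp-ya\beta,\qquad D_{\rho n}=\sqrt a\,(a\beta-\omega/2).\tag{2.2}$$

The modulus $s=|D|$ satisfies
$$s^2=\tfrac n{n-1}f^2+\tfrac12af'^2+\tfrac{n-2}{n-1}(ah')^2.$$
Differentiating and using $(ah')'=-(n-1)\beta-f'$, we get
$$ss'=\tfrac12f'\big(Lf+(n-2)y\omega\big)-(n-2)ah'\beta.\tag{2.3}$$

Let $\Sigma$ be a zero-homogeneous, $O(n-1)$-equivariant, $\mathbb S$-valued field that is smooth away from $0$. Then
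$$\mathcal R\Sigma:=2x\cdot\operatorname{div}\Sigma=2n\Sigma_{rr}-\frac{2a}q\Big(\frac{q\,\Sigma_{r\theta}}{\sqrt a}\Big)'.\tag{2.4}$$
The tangential part of $\operatorname{div}\Sigma$ on the sphere is a function of $\theta$ times $e_\theta$, so it is the gradient of a smooth function $P_0$. Therefore
$$\mathcal R\Sigma=c\ \text{ constant}\quad\Longrightarrow\quad\operatorname{div}\Sigma=\nabla\big(\tfrac c2\log r+P_0(x/r)\big).\tag{2.5}$$
This holds in distributions on all of $\mathbb R^n$, because the stress and pressure grow at most logarithmically at $0$. For a scalar function $\nu(y)$,
$$\mathcal R(\nu D)=\frac aq(q\nu f')'+2n\nu f=\nu Lf+af'\nu'.\tag{2.6}$$

The base flow is given by $h_0=ny$. For it, $f_0=ny^2-1$, $Lf_0=\omega_0=\beta_0=0$, and
$$D=E:=\operatorname{diag}(-1,\dots,-1,n-1).$$
If $h=h_0+\varepsilon h_1+o(\varepsilon)$ in $C^\infty$ on a compact interval, then (2.3) gives
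$$(\log s)'=\varepsilon X[h_1]+o(\varepsilon),\qquad (n-1)X[h_1]=yLf_1+(n-2)(y^2\omega_1-a\beta_1).\tag{2.7}$$

## 3. The linearized profile

### Two building blocks

The function $h_*=-\frac nq\int_{-1}^y\frac qa$ is smooth on $[-1,1)$ and has $f_*=1$. From (2.7),
$$X[h_*]=-\tfrac32\quad(n=3),\qquad X[h_*]=\tfrac23h_*\quad(n=4).$$
Both are negative on $[-1,1)$. With $I=n\int_{-1}^1q/a$, we have $\psi_*\to(n-1)I$ and $q\omega_*\to2I$ as $y\to1$.

For $0\le y\le1$ set $v=2y^2-1$, and let dots denote $d/dv$. Given $\Psi\in C^\infty[-1,1]$ vanishing near $v=-1$, put $h_\Psi=0$ for $y\le0$ and
$$h_\Psi=-y\int_0^y\frac{\Psi(v)}{y^2aq}\,dy\qquad(0<y<1).$$
Then $\psi_\Psi=\Psi(v)$, and (2.1) gives
$$q\omega_\Psi=\tfrac4n\dot\Psi,\qquad qLf_\Psi=\tfrac{16}nya\ddot\Psi,\qquad q(y^2\omega_\Psi-a\beta_\Psi)=\tfrac4nv\dot\Psi-\Psi .$$

We take
$$h_1=\gamma h_*+h_\Psi,\qquad \gamma=-\frac{\Psi(1)}{(n-1)I},\qquad k=\frac{2\Psi(1)}{n-1}-\frac4n\dot\Psi(1).$$
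Then $\psi_1(1)=0$. Since $(h_1/y)'=-\psi_1/(y^2aq)$, it follows that
$$qh_1\to0,\qquad q\omega_1\to-k,\qquad qf_1'\to-k\qquad(y\to1).\tag{3.1}$$

When $n=3$ we also use a function $b\in C_c^\infty(0,2)$, which will define the norm, and set
$$m=ya\beta_1=\tfrac13\psi_1'+y\psi_1/a,\qquad g=b'(m).$$
When $n=4$, set $g=0$. In both cases write $X=X[h_1]$ and, for $0<y<1$,
$$N=\frac{2n\gamma-Lf_1-(4g-2yag')}{2nya}.\tag{3.2}$$
To first order, $\varepsilon N$ will be the logarithmic derivative of the viscosity. Define
$$Z\Psi=(n-2)\big(\tfrac n4\Psi-v\dot\Psi\big),\qquad w=v^2+1-\tfrac2n,$$
$$\mathcal P\Psi=w\ddot\Psi+Z\Psi,\qquad J=g/y-2ya\dot g .$$
With $\kappa=-\frac{n(n-1)}4qX[h_*]>0$, the formulas above give, for $0<y<1$,
$$\begin{aligned}-\tfrac{n(n-1)}4\,qX&=\gamma\kappa+Z\Psi-(1-v^2)\ddot\Psi,\\ -\tfrac{n(n-1)}4\,q(X+N)&=\gamma\kappa+\mathcal P\Psi+J.\end{aligned}\tag{3.3}$$

**Proposition 3.** *There is a $\Psi$, vanishing near $-1$ and affine near $1$, such that $\gamma,k>0$ and*
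$$X<0\ \text{ on }[-1,1),\qquad X+N<0\ \text{ on }(0,1).$$
*For $n=3$ one can take $b=\delta b_0$, where $\mu>0$ and $b_0\in C_c^\infty(\mu,2)$ are fixed and $\delta>0$ is any sufficiently small number. In that case also $k<2\mu$, $m>-\mu$ on $[-1,1)$, and $|m|<\mu$ on $[-1,0]$.*

*Proof.* The numbers $\gamma,k$, and the functions $m,J$ on $0<y<1$, make sense for every smooth $\Psi$, through $\psi_1=\gamma\psi_*+\Psi(v)$. We first find $\bar\Psi\in C^\infty[-1,1]$ with $k>0$,
$$\bar\Psi(-1)=0,\qquad \dot{\bar\Psi}(-1)>0,\qquad \bar\Psi(1)<0,$$
and, on $[-1,1]$,
$$\ddot{\bar\Psi}<0,\qquad Z\bar\Psi>0,\qquad \mathcal P\bar\Psi+J>0.\tag{3.4}$$

*Dimension four.* Take $\bar\Psi=(1+v)(\frac34-v)$. Then $Z\bar\Psi=\frac32+2v^2$, $\mathcal P\bar\Psi=\frac12$ and $k=\frac{23}{12}$.

*Dimension three.* The even function
$$\Psi_e=\operatorname{Re}\,(1+i\sqrt3\,v)^{3/2}$$
satisfies $\mathcal P\Psi_e=0$ and $\ddot\Psi_e<0$, hence $Z\Psi_e>0$. It has $k=\sqrt6$. However, it vanishes at both endpoints. This is the borderline mentioned in the introduction, and we use $J$ to cross it.

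To compute the function $m_e$ associated with $\Psi_e$, put $\sqrt3v=\tan\zeta$ and $\zeta=\frac\pi3-2\varphi$, with $0\le\varphi\le\frac\pi3$. Then
$$\Psi_e=\frac{\sin3\varphi}{\cos^{3/2}\zeta},\quad \dot\Psi_e=-\frac{3\sqrt3\sin(\zeta/2)}{2\cos^{1/2}\zeta},\quad a=\frac{\sin2\varphi}{\sqrt3\cos\zeta},\quad y^2=\frac{\sin(\frac\pi3+2\varphi)}{\sqrt3\cos\zeta}.$$
Consequently
$$m_e=y\Big(\frac43\dot\Psi_e+\frac{\Psi_e}a\Big)=\frac{y\sqrt{3\cos\zeta}}{\cos\varphi},\qquad m_e^2=2-\tfrac12(\sqrt3\tan\varphi-1)^2 .$$
So $m_e\ge0$, and it attains its maximum $\sqrt2$ only at $v=0$.

Let $\Omega=w^{-3/2}\Psi_e$. At $v=0$ the function $\Omega/y+\frac d{dv}(2ya\Omega)$ equals $3\Omega/(4y)>0$. Fix $\mu\in(\sqrt{3/2},\sqrt2)$ such that this function is positive on $\{m_e\ge\mu\}$. Fix $b_0\in C_c^\infty(\mu,2)$ with $b_0'\ge0$ on $(\mu,\sqrt2]$ and $b_0'(\sqrt2)>0$. Put $g_0=b_0'(m_e)$ and $J_0=g_0/y-2ya\dot g_0$. Integration by parts gives $\int_{-1}^1\Omega J_0\,dv>0$.

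Choose a constant $\eta>0$ with $\int\Omega(\eta-J_0)\,dv<0$, and solve
$$\mathcal P\Psi_c=\eta-J_0,\qquad \Psi_c(-1)=\dot\Psi_c(-1)=0.$$
We have
$$\Omega\,\mathcal P\Psi_c=\frac d{dv}\Big[w^{-1/2}(\Psi_e\dot\Psi_c-\dot\Psi_e\Psi_c)\Big].$$
Integrating and using $\dot\Psi_e(1)<0$, we obtain $\Psi_c(1)<0$.

Set $\bar\Psi=\Psi_e+\delta\Psi_c$ and $b=\delta b_0$. The function $m$ depends linearly on $\Psi$, and since $\psi_1(1)=0$,
$$\sup_{0\le y<1}|m|\le C\|\Psi(2y^2-1)\|_{C^1[0,1]}.\tag{3.5}$$
Thus $m=m_e+O(\delta)$, uniformly and in $C^1_{\rm loc}(0,1)$. It follows that $J$ is supported in a fixed compact subset of $(0,1)$, and
$$\mathcal P\bar\Psi+J=\delta\eta+O(\delta^2)>0 .$$
The other requirements on $\bar\Psi$ hold for small $\delta$. So does $k=\sqrt6+O(\delta)<2\mu$.

*Modification at the endpoints.* Let $\sigma>0$ be small. Take $\chi\in C_c^\infty(-1+\sigma,1)$ with $0\le\chi\le1$ and $\chi=1$ on $[-1+2\sigma,1-\sigma]$. Since $1/(1+v)$ is not integrable, there is $\phi\in C_c^\infty(-1,-1+\sigma)$ with $\int\phi=1$ and $0\le\phi\le\sigma/(1+v)$. Define $\Psi$ by
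$$\ddot\Psi=\chi\ddot{\bar\Psi}+\dot{\bar\Psi}(-1)\,\phi,\qquad \Psi(-1)=\dot\Psi(-1)=0 .$$
Then $\Psi-\bar\Psi=O(\sigma)$ in $C^1[-1+\sigma,1]$. As $\sigma\to0$, this difference also tends to zero in $C^\infty_{\rm loc}(-1,1)$ and in the norm in (3.5). Hence $\gamma,k$ converge, and $m,J$ converge uniformly, to their values for $\bar\Psi$.

For $v\ge-1+\sigma$ we have $\ddot{\bar\Psi}\le\ddot\Psi\le0$, so (3.4) makes both right sides of (3.3) positive. For $v\le-1+\sigma$ we have $Z\Psi\ge0$, $\ddot\Psi\ge0$, $J=0$ and $(1-v^2)\ddot\Psi\le C\sigma<\gamma\kappa$, so both are again positive. Finally, for $y\le0$ we have $X=\gamma X[h_*]<0$ and, when $n=3$, $m=O(\gamma)=O(\delta)$. ∎

Fix this profile from now on. For $n=3$, let $\lambda_1\ge\lambda_2\ge\lambda_3$ denote the eigenvalues of a matrix in $\mathbb S$.

## 4. The low-viscosity core

**Proposition 4.** *If $y_1<1$ is close enough to $1$, then for all small $\varepsilon>0$ there are $h,\nu\in C^\infty[y_1,1]$ such that:*

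1. *$\mathcal R(\nu DU_h)=2n\gamma\varepsilon$.*
2. *$\nu>0$, $\nu'\le0$, $\nu$ is constant near $1$, and $s'<0$ on $[y_1,1)$.*
3. *On each compact subset of $[y_1,1)$, $\nu=1$ for small $\varepsilon$, and $h=h_0+\varepsilon h_1+o(\varepsilon)$ in $C^\infty$.*
4. *If $n=3$, then $DU_h\to E$ uniformly and $\limsup_{\varepsilon\to0}\varepsilon^{-1}\max(\lambda_2-\lambda_3)<\mu$.*

*Proof.* **Step 1: a sharp interface.** By (3.1), $K(y):=-qf_1'\to k$ as $y\to1$. Take $y_1\ge3/4$ so that $K>0$ and $Lf_1=2n\gamma$ on $[y_1,1)$. The function
$$(f_0+\varepsilon f_1)'=2ny-\varepsilon K/q$$
has a first zero $y_\varepsilon\in(y_1,1)$. It satisfies $y_\varepsilon\to1$ and $q(y_\varepsilon)\sim\varepsilon k/(2n)$.

Let $f=f_0+\varepsilon f_1$ on $[y_1,y_\varepsilon]$, and extend $f$ as a constant to the *cap* $[y_\varepsilon,1]$. Define
$$h=\frac nq\int_y^1\frac qa f,$$
in accordance with (2.1). Then $f\in C^{1,1}$ and $0\le f'\le2n$. Hence $f\to f_0$ and $h\to h_0$ uniformly on $[y_1,1]$.

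On $[y_1,y_\varepsilon]$, the function $q(h-h_0-\varepsilon h_1)$ is constant by (2.1). Evaluating it at $y_\varepsilon$ and using (3.1) shows that the constant is $o(\varepsilon)$. This gives the expansion in item 3, as well as
$$q\omega=\varepsilon q\omega_1+o(\varepsilon)\ \text{ on }[y_1,y_\varepsilon],\qquad \omega=-2n+o(1)\ \text{ on the cap}.\tag{4.1}$$

We have $Lf>0$ on both pieces. By (2.1), $\omega<0$ and $q|\omega|$ is decreasing. Therefore
$$0\le\beta-\omega=\frac n{aq}\int_y^1yq|\omega|\,dy\le\frac n2|\omega|,\qquad\text{so}\qquad|\beta|\le|\omega|.\tag{4.2}$$
Also,
$$h'=\frac1{aq}\int_y^1q\big(nf'-(n-1)h\big),\qquad \lim_{y\to1}\frac1{aq}\int_y^1q=\frac1{n+1}.\tag{4.3}$$
In particular $|h'|\le C_0$, with $C_0$ depending only on $n$.

**Step 2: monotonicity of $s$.** By (4.1), if $y_1$ is close to $1$, then $Lf=2n\gamma\varepsilon\le|\omega|/4$ on $[y_1,y_\varepsilon]$. Since $f'=0$ on the cap, (2.3) gives on all of $[y_1,1]$
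$$ss'\le-\tfrac14f'|\omega|-(n-2)ah'\beta.\tag{4.4}$$

First consider the region $\varepsilon k/q\le2n-\frac12$. There $f'\ge2ny-(2n-\frac12)K/k\ge\frac14$ if $y_1$ is close to $1$. After moving $y_1$ closer to $1$ if necessary,
$$ss'\le|\omega|\big(-\tfrac1{16}+2C_0a\big)<0 .$$

The complementary region is an interval that contains the cap and shrinks to $y=1$. On it, $0\le f'\le\frac12+o(1)$ and $h=n+o(1)$. By (4.3),
$$-\frac{n(n-1)}{n+1}-o(1)\le h'<0,\qquad \beta=f'-h-yh'\le\frac12-\frac{2n}{n+1}+o(1)<0 .$$
So (4.4) is again negative for $y<1$.

**Step 3: the eigenvalues when $n=3$.** Here $q=a$, $\omega=O(1)$ and $a\omega=O(\varepsilon)$. By (2.2) and (4.2), $D\to E$ uniformly. The smaller eigenvalue of the $(\rho,x_3)$ block is $D_{\rho\rho}-(\frac13+o(1))D_{\rho3}^2$. Hence
$$\lambda_2-\lambda_3=\big|ya\beta+(\tfrac13+o(1))\,a(a\beta-\omega/2)^2\big|.$$
Put $\xi=a/a(y_\varepsilon)$. Write $\approx$ for equality up to an error that is uniformly as small as we wish when $y_1$ is close to $1$ and then $\varepsilon$ is small. By (4.1) and (4.2),
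$$\frac{a|\omega|}{\varepsilon k}\approx\min(\xi,1),\qquad|\omega|\approx6\min(1,\xi^{-1}),$$
$$\frac{a\beta}{\varepsilon k}\approx-\min(\xi,1)+\frac3{2\xi}\int_0^\xi\min(\tau,1)\,d\tau .$$
Therefore
$$\frac{\lambda_2-\lambda_3}{\varepsilon k}\approx\begin{cases}\xi/4,&\xi\le1,\\[2pt] \frac12-\frac1{4\xi},&\xi\ge1.\end{cases}$$
Since $k/2<\mu$, item 4 follows.

**Step 4: smoothing the interface.** Fix $\varepsilon$, and put $\nu_c=\gamma\varepsilon/f(y_\varepsilon)\in(0,1)$. Let $\bar\nu$ be smooth and nonincreasing, equal to $1$ on $(-\infty,-1]$ and to $\nu_c$ on $[0,\infty)$. Set $\nu_\ell(y)=\bar\nu((y-y_\varepsilon)/\ell)$.

On the cap, $(f,h)$ is smooth and solves
$$\frac aq(q\nu_\ell f')'+2n\nu_\ell f=2n\gamma\varepsilon,\qquad (qh)'=-n\frac qaf .$$
Continue it to a smooth solution $(f_\ell,h_\ell)$ on $[y_1,1]$.

On $[y_1,y_\varepsilon]$, this is a linear first-order system for $(f_\ell,q\nu_\ell f'_\ell,qh_\ell)$ with coefficients bounded independently of $\ell$. Since $f'(y_\varepsilon)=0$, we get $f_\ell'=O(\ell)$ in the layer $[y_\varepsilon-\ell,y_\varepsilon]$. We also get $(f_\ell,h_\ell)\to(f,h)$ in $C^1$ as $\ell\to0$. By (2.6), $Lf_\ell=O(1)$ in the layer, and $Lf_\ell=Lf$ outside it.

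It follows from (2.3) that $s_\ell s_\ell'\to ss'$ uniformly on $[y_1,y_\varepsilon]$, where the limit is strictly negative. Choose $\ell$ so small that this sign persists and the $C^1$ error is below $\varepsilon^2$. On compact subsets of $[y_1,1)$, the equations bound the higher derivatives of the error by $O(\varepsilon^2)$. All four assertions follow. ∎

## 5. Proof of Theorem 1

### The norm

For $n=4$, let $H(A)=\frac12|A|^2$. For $n=3$, let
$$H(A)=\tfrac12|A|^2-B(A)-B(-A),\qquad B(A)=\frac{\varepsilon^2\lambda_1^2}4\,b\Big(\frac{2(\lambda_2-\lambda_3)}{\varepsilon\lambda_1}\Big).$$
The function $B$ is two-homogeneous and vanishes near every nonzero matrix with a repeated eigenvalue. So it is smooth away from $0$. Its second derivatives with respect to the eigenvalues are $O(\delta)$, uniformly for $\varepsilon\le1$.

Davis's theorem [Da] states that an isotropic function is convex if and only if the corresponding symmetric function of the eigenvalues is convex. Applied to $C\delta|A|^2\pm B$, it gives $|\nabla^2B|\le C'\delta$. Thus, for small $\delta$, $H$ is uniformly convex. Then $\|A\|=\sqrt{2H(A)}$ is an isotropic norm, within $O(\delta)$ of $|A|$ in $C^2$ of the unit sphere.

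### Gluing

Fix $0<y_-<y_0<y_1<y_+<1$ such that $h_\Psi=0$ on $[-1,y_0]$ and, if $n=3$, $|m|<\mu$ there. Given $\tilde\gamma$ with $|\tilde\gamma-\gamma|\le\sqrt\varepsilon$, define
$$h=\begin{cases}h_0+\varepsilon\tilde\gamma h_*&\text{on }[-1,y_-],\\ h_0+\varepsilon h_1&\text{on }[y_0,y_1],\\ \text{the function from Proposition 4}&\text{on }[y_+,1].\end{cases}$$
On the two remaining intervals, interpolate using fixed smooth cutoffs. Then $h\in C^\infty[-1,1]$, and
$$h=h_0+\varepsilon h_1+o(\varepsilon)\quad\text{in }C^\infty[-1,y_+],$$
uniformly in $\tilde\gamma$.

Let $D=DU_h$ and $\Sigma=\nabla H(D)$. For $n=4$, $\Sigma=D$. For $n=3$, (2.2) shows that $\lambda_2-\lambda_3=|\varepsilon m+o(\varepsilon)|$ on $[-1,y_+]$. Together with item 4 of Proposition 4, this gives $\Sigma=D$ and $\|D\|=|D|$ outside $[y_-,y_+]$.

Inside $[y_-,y_+]$, $B$ contributes only where $m>0$, because $m>-\mu$. There the azimuthal vector $e_\perp$ is the eigenvector for $\lambda_2$. The other two eigenvalues belong to the $(\rho,x_3)$ block and are uniformly separated. They and their eigenvectors therefore depend smoothly on that block, and
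$$\Sigma=D+\varepsilon g\,(e_\rho\otimes e_\rho-e_\perp\otimes e_\perp)+o(\varepsilon),\qquad\|D\|=|D|+O(\varepsilon^2)$$
in $C^1[y_-,y_+]$.

In both dimensions, (2.4) now gives, on $[y_-,y_+]$,
$$\mathcal R\Sigma=\varepsilon(Lf_1+4g-2yag')+o(\varepsilon),\qquad-2\sqrt a\,\Sigma_{r\theta}=2nya+O(\varepsilon).$$
Thus
$$\mathcal R(\nu\Sigma)=\nu\,\mathcal R\Sigma-2\sqrt a\,\Sigma_{r\theta}\,\nu'=2n\gamma\varepsilon\tag{5.1}$$
is a nonsingular linear equation for $\nu$ on this interval. Use it to continue the viscosity of Proposition 4, which has $\nu(y_+)=1$, down to $y_-$. By (3.2),
$$\nu=1+O(\varepsilon),\qquad(\log\nu)'=\varepsilon N+o(\varepsilon)\qquad\text{on }[y_-,y_+].\tag{5.2}$$

The quantity $\tilde\gamma\,\nu(y_-)-\gamma$ is continuous in $\tilde\gamma$ and has opposite signs at $\tilde\gamma=\gamma\pm\sqrt\varepsilon$. Choose $\tilde\gamma$ so that it vanishes. On $[-1,y_-]$ we have $\mathcal R\Sigma=2n\tilde\gamma\varepsilon$, so the constant $\nu(y_-)$ solves (5.1) there.

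We obtain a positive solution $\nu$ of (5.1) on $[-1,1]$ that is constant near both endpoints. It is smooth, because the equation is nonsingular at $y_\pm$.

### The constitutive law

Put $\hat s=\|D\|$ and fix $\varepsilon$ small. By (2.7), (5.2) and Propositions 3 and 4,
$$\hat s'<0\quad\text{and}\quad(\nu\hat s)'<0\qquad\text{on }[-1,1).\tag{5.3}$$
Hence
$$\Phi'(\hat s(y))=\nu(y)\hat s(y)$$
defines a function $\Phi'$ on $[\hat s(1),\hat s(-1)]$. It is a constant multiple of its argument near each endpoint. So it is smooth, and $\Phi''>0$ by (5.3).

Set $\Phi(s)=\nu(1)s^2/2$ for $s\le\hat s(1)$. Continue $\Phi$ smoothly beyond $\hat s(-1)$ with $\Phi''>0$ and $\Phi''(s)=s^{p-2}$ for large $s$. Then $\Phi''(s)$ and $\Phi'(s)/s$ are both comparable to $(1+s)^{p-2}$.

Let $W(A)=\Phi(\|A\|)$. Convexity of the norm gives, at $s=\|A\|>0$,
$$\min\{\Phi'',\Phi'/s\}\,\nabla^2H\le\nabla^2W\le\max\{\Phi'',\Phi'/s\}\,\nabla^2H .$$
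For $n=4$, $W$ is therefore a $p$-potential. For $n=3$ we must also make $W$ smooth at $0$. Here $\hat s$ is uniformly close to $\sqrt6$, so $W=\nu(1)H$ on $\{|A|\le3/2\}$. Multiply $B(A)+B(-A)$ by a fixed radial cutoff that vanishes near $0$ and equals $1$ for $|A|\ge1$. This preserves the $O(\delta)$ Hessian bound and yields a $p$-potential.

By construction $S(DU_h)=\nu\Sigma$. By (5.1) and (2.5), $U=U_h$ solves (1.1) with pressure
$$P=n\gamma\varepsilon\log|x|+P_0(x/|x|).$$
On the two halves of the $x_n$-axis, $|DU|$ takes the different values $\hat s(\pm1)$.

For $n>4$, use the same $\Phi$ as for $n=4$ and the field $(U(x_1,\dots,x_4),0)$. ∎

## 6. A singular steady state with smooth force

**Proposition 5.** *For $W$ as above and $\iota\in\{0,1\}$, equation (1.2) has a steady weak solution $V\in W^{1,\infty}(\mathbb T^n)\setminus C^1(\mathbb T^n)$ with a force $F_0\in C^\infty(\mathbb T^n)$.*

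*Proof.* It suffices to treat $n=3,4$, since dummy variables can be added. Let $\mathcal H_d$ be the space of finite sums of terms $r^d(\log r)^l\,G(x/r)$ with $G$ smooth and $l\ge0$ an integer. Consider
$$\mathcal L(u,\pi)=\big(-\operatorname{div}(\mathbb A\,Du)+\nabla\pi,\ \operatorname{div}u\big),\qquad\mathbb A=\nabla^2W(DU),$$
where $\mathbb A$ acts on the trace-free part. Its coefficients are zero-homogeneous and smooth away from $0$. It is elliptic in the sense of Douglis and Nirenberg, with the usual Stokes weights. Indeed, a null vector $(u,\pi)$ of the symbol at $\xi\ne0$ has $u\cdot\xi=0$. Pairing the first equation with $\bar u$ gives $u=0$, and then $\pi=0$.

For functions $u,\pi$ on the sphere, write $\mathcal L(r^\zeta u,r^{\zeta-1}\pi)=(r^{\zeta-2}G,r^{\zeta-1}\tilde G)$, and let $\mathfrak A(\zeta)(u,\pi)=(G,\tilde G)$. We use the standard fact that the pencil $\mathfrak A$ of such an elliptic system has an inverse on smooth functions that is meromorphic in $\zeta\in\mathbb C$ (see [AV, KMR]).

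Apply $\mathfrak A(\zeta)^{-1}$ to $(G,0)$, restore the powers of $r$, multiply by $l!\,(\zeta-d)^{-l-1}$, and take the residue at $\zeta=d$. This solves $\mathcal L(u,\pi)=(r^{d-2}(\log r)^lG,0)$. Hence
$$\mathcal L(\mathcal H_d\times\mathcal H_{d-1})\supset\mathcal H_{d-2}\times\{0\}.\tag{6.1}$$

Seek a formal unforced steady solution $\sum_{j\ge0}(V_j,Q_j)$ with $(V_0,Q_0)=(U,P)$ and $(V_j,Q_j)\in\mathcal H_{2j+1}\times\mathcal H_{2j}$. Expand $S$ in its Taylor series at $DU$. For $j\ge1$, the terms of degree $2j-1$ give $\mathcal L(V_j,Q_j)=(G_j,0)$, where $G_j\in\mathcal H_{2j-1}$ depends only on $V_0,\dots,V_{j-1}$. These equations can be solved successively by (6.1).

Each $V_j$ is the divergence of the antisymmetric tensor
$$A_j(x)=\int_0^1\tau^{n-2}\big(V_j(\tau x)\otimes x-x\otimes V_j(\tau x)\big)\,d\tau\in\mathcal H_{2j+2}.$$
Let $\chi\in C_c^\infty(B_1)$ equal $1$ near $0$. As in Borel's lemma, choose $r_j\downarrow0$ rapidly and set
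$$V=\operatorname{div}\sum_j\chi(x/r_j)A_j,\qquad Q=\sum_j\chi(x/r_j)Q_j.$$
These functions are smooth away from $0$ and supported in a small ball. They have the formal series as asymptotic expansions at $0$, together with all derivatives.

The field $V$ is divergence-free and Lipschitz, and $\nabla V-\nabla U\to0$ at the origin. The residual
$$F_0=\iota\,V\cdot\nabla V-\operatorname{div}S(DV)+\nabla Q$$
vanishes to infinite order at $0$, with all its derivatives. So it is smooth. As in (2.5), the equation holds in distributions across the origin. Finally, periodize. ∎

## 7. Proof of Theorem 2

We steer the fluid from rest exactly to $V$. The method alternates dissipation with control of low frequencies, following the idea of Lebeau and Robbiano [LeR].

Assume first that $\iota=0$ or $p\ge(n+2)/2$. Then for each smooth force, (1.2) has a unique global weak solution $u\in C_tL^2\cap L^p_tW^{1,p}$. Its time derivative belongs to the dual of the divergence-free part of $L^p_tW^{1,p}$, so the energy estimates below are justified [La, MNRR].

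**An energy estimate.** Suppose that $F=F_0+\partial_tY$ on some time interval, with $Y$ smooth and divergence-free. Put $z=u-V-Y$ and $M=\sup_t\|Y\|_{C^1}$. Subtract the equation for $V$ and test with $z$. Since $p\ge2$ and $V$ is Lipschitz,
$$\int\big(S(Du)-S(DV+DY)\big):Dz\ge\tfrac\lambda2\|\nabla z\|_2^2,$$
$$|S(DV+DY)-S(DV)|\le C(1+M)^{p-2}M .$$
The convective terms equal
$$\int\big(z\cdot\nabla(V+Y)\big)\cdot z-\int\big((V+Y)\otimes(V+Y)-V\otimes V\big):\nabla z .$$
Young's inequality gives
$$\frac d{dt}\|z\|_2^2+\frac\lambda2\|\nabla z\|_2^2\le C(1+M)\|z\|_2^2+C(1+M)^{2p}M^2.\tag{7.1}$$

**The iteration.** Let $T_j=T(1-1/j)$ and $e_j=\|u(T_j)-V\|_2$. Suppose the force has been chosen up to time $T_j$, with $e_j\le e_1=\|V\|_2$. We choose it on $[T_j,T_{j+1}]$ so that $e_{j+1}\le e_j/2$. Constants below are independent of $j$ and of a large parameter $\Lambda$.

First evolve with force $F_0$. By (7.1) with $Y=0$, there is a time $\tau_j$ in the first half of the interval with
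$$\|u(\tau_j)-V\|_2\le Ce_j,\qquad\|\nabla(u(\tau_j)-V)\|_2\le Cje_j .$$
Let $Y_j$ be the Fourier truncation of $u(\tau_j)-V$ to frequencies at most $\Lambda j$. Then
$$\|u(\tau_j)-V-Y_j\|_2\le Ce_j/\Lambda,\qquad\|Y_j\|_{C^l}\le C_l(\Lambda j)^{n+l}e_j .$$

Put $\ell_j=(\Lambda j)^{-(n+1)(2p+2)-2}$. For large $\Lambda$ we have $\tau_j+\ell_j<T_{j+1}$. Fix a smooth function $\chi$ on $[0,1]$ that equals $1$ near $0$ and $0$ near $1$. On $[\tau_j,\tau_j+\ell_j]$, use the force $F_0+\partial_tY$, where
$$Y(t)=\chi\big((t-\tau_j)/\ell_j\big)Y_j .$$
After that, return to $F_0$. The choice of $\ell_j$ gives
$$\ell_j(1+M)\le C,\qquad\ell_j(1+M)^{2p}M^2\le Ce_j^2/\Lambda^2.$$
Applying (7.1) on $[\tau_j,\tau_j+\ell_j]$, and then with $Y=0$, we obtain $e_{j+1}\le Ce_j/\Lambda$. Fix $\Lambda$ so large that $C/\Lambda\le1/2$.

**Conclusion.** We have $e_j\le2^{1-j}e_1$. Each space-time derivative of the $j$-th correction $\partial_tY$ is bounded by $2^{-j}$ times a polynomial in $j$. The corrections have disjoint time supports, which accumulate only at $T$. So the force, extended by $F_0$ for $t\ge T$, is smooth. Continuity in $L^2$ gives $u(T)=V$, and uniqueness gives $u(t)=V$ for $t\ge T$.

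Finally let $\iota=1$ and $2\le p<(n+2)/2$. Suppose that every smooth force admitted a smooth solution on $[0,T]$ starting from rest. Smooth solutions are unique and satisfy (7.1), so the construction would apply to them. It would give a smooth solution with $u(T)=V\notin C^1$, a contradiction. ∎
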